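\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\newtheorem{rmk}{Remark}
\newtheorem{quest}{Question}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\OP}{\operatorname}
\newcommand{\Symp}{\OP{Symp}^c}
\newcommand{\Diff}{\OP{Diff}}
\newcommand{\Top}{\OP{Top}}
\newcommand{\sign}{\OP{sign}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}

\title{Milnor spheres and reparametrised Dehn twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A family of diffeomorphisms of $S^n$ determines both a homotopy sphere and a family of Dehn twists of $T^*S^n$, or of an $A_m$-Milnor fibre. Dimitroglou Rizell and Evans proved that the family of twists is noncontractible if the homotopy sphere bounds no parallelisable manifold. We prove this for every exotic sphere except the Kervaire sphere. The new ingredient is that every closed exact Lagrangian in $T^*S^{4j-1}$ is diffeomorphic to $S^{4j-1}$. We also show that homotopy $7$-spheres are determined by their symplectic cotangent bundles, and that for $n\geq 6$ infinitely many homotopy groups of $\Symp(T^*S^n)$ contain elements of infinite order. The proofs use the duality of a generating function to compute the signature of a Legendrian cobordism.
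\end{abstract}

\maketitle

\section{Introduction}

A Lagrangian embedding $\ell\colon S^n\to X$ determines a Dehn twist $\tau_\ell$ in the group $\Symp(X)$ of compactly supported symplectomorphisms \cite{Arnold}. The twist is built from the round metric, so it does not change when $\ell$ is precomposed with an element of $O(n+1)$. Dimitroglou Rizell and Evans \cite{DRE} discovered that other reparametrisations can change it. This paper studies how much of the parametrisation the twist remembers.

For $m\geq1$, consider the Milnor fibre
\[A^n_m=\Big\{\prod_{i=0}^m(z_0-i)+z_1^2+\dots+z_n^2=0\Big\}\subset\CC^{n+1}\]
with its standard matching spheres $L_1,\dots,L_m$. The case $m=1$ is $T^*S^n$ with its zero-section. Throughout, $\ell$ is a parametrisation of one of the $L_i$.

\begin{dfn}
Let $\alpha\in\pi_k(\Diff^+(S^n))$ be represented by a family $\phi_s$, $s\in S^k$, and put $N=n+k+1$. We write
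\[\cD(\alpha)=[\tau_\ell^{-1}\tau_{\ell\circ\phi_s}]\in\pi_k(\Symp(A^n_m)).\]
We write $S_\alpha$ for the homotopy $N$-sphere obtained by gluing $D^{n+1}\times S^k$ to $S^n\times D^{k+1}$ along $(x,s)\mapsto(\phi_s(x),s)$. For $k\geq1$ the map $\cD$ is a homomorphism.
\end{dfn}

Let $\Theta_N$ be the group of oriented homotopy $N$-spheres, and $bP_{N+1}$ the subgroup of those bounding parallelisable manifolds. Theorem 1 and Proposition 1.1 of \cite{DRE} together say that
\begin{equation}\label{eq:DRE}
\cD(\alpha)=0\quad\Longrightarrow\quad S_\alpha\in bP_{N+1}.
\end{equation}
For $N\geq 5$, the group $bP_{N+1}$ vanishes if $N$ is even. If $N\equiv1\bmod4$ it has order at most two and is generated by the Kervaire sphere. If $N\equiv3\bmod 4$ it is a cyclic group, generated by the Milnor sphere, whose order grows faster than exponentially \cite{KM}. Our first result removes this last family of exceptions entirely.

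\begin{mainthm}\label{thm:twist}
Let $\alpha\in\pi_k(\Diff^+(S^n))$ and $N=n+k+1\geq5$. Suppose that $S_\alpha$ is not diffeomorphic to $S^N$ and, if $N\equiv1\bmod4$, that it is not the Kervaire sphere. Then $\cD(\alpha)$ is nontrivial in $\pi_k(\Symp(A^n_m))$ for every $m\geq1$. In particular this holds in $\pi_k(\Symp(T^*S^n))$.
\end{mainthm}

For $k=0$ this gives a complete classification in three quarters of all dimensions.

\begin{cor}\label{cor:pi0}
Let $n\geq5$, $n\not\equiv0\bmod4$, and $\phi,\psi\in\Diff(S^n)$. Then $\tau_{\ell\circ\phi}$ and $\tau_{\ell\circ\psi}$ are isotopic in $\Symp(A^n_m)$ if and only if $\psi^{-1}\phi$ is isotopic to an element of $O(n+1)$.
\end{cor}

For example, there are exactly $28$ isotopy classes of Dehn twists along the zero-section of $T^*S^6$, and exactly $992$ along that of $T^*S^{10}$. The criterion \eqref{eq:DRE} separates none of them, since $\Theta_7=bP_8$ and $\Theta_{11}=bP_{12}$. Likewise, every homotopy $7$-sphere has the form $S_\alpha$ with $n=5$ and $k=1$ \cite{Cerf}, so $\pi_1(\Symp(T^*S^5))$ has a subgroup which surjects onto $\ZZ/28$.

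Theorem \ref{thm:twist} comes from a result on nearby Lagrangians. If $\Sigma$ is an oriented homotopy sphere and $L\subset T^*\Sigma$ is a closed exact Lagrangian, then the projection $L\to\Sigma$ is a homotopy equivalence \cite{AbNearby,Kragh}. We orient $L$ so that it has degree one.

\begin{mainthm}\label{thm:nearby}
Let $N=4j-1\geq7$, let $\Sigma\in\Theta_N$, and let $L\subset T^*\Sigma$ be a closed exact Lagrangian. If $[L]-[\Sigma]\in bP_{N+1}$, then $[L]=[\Sigma]$ in $\Theta_N$.
\end{mainthm}

In these dimensions Ekholm, Kragh and Smith \cite{EKS} proved that $[L]=\pm[\Sigma]$ in $\Theta_N/bP_{N+1}$. The hypothesis of Theorem \ref{thm:nearby} is therefore automatic when $\Sigma\in bP_{N+1}$, and we obtain the following.

\begin{cor}\label{cor:nearby}
Let $N=4j-1\geq7$ and $\Sigma\in bP_{N+1}$, for instance $\Sigma=S^N$. Every closed exact Lagrangian in $T^*\Sigma$ is diffeomorphic to $\Sigma$. In particular, two homotopy spheres of dimension $7$, or two of dimension $11$, have symplectomorphic cotangent bundles only if they are diffeomorphic.
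\end{cor}

Since $\Theta_N$ is finite, the invariant $S_\alpha$ cannot show that a class has infinite order. Our proof controls a finer, rational invariant, which can.

\begin{mainthm}\label{thm:infinite}
Let $n\geq6$, $k\geq n$ and $n+k\equiv2\bmod4$. There is a class $\alpha\in\pi_k(\Diff^+(S^n))$ such that $\cD(\alpha)$ has infinite order in $\pi_k(\Symp(A^n_m))$ for every $m\geq1$.
\end{mainthm}

The rational Hurewicz map of a connected H-space is injective \cite{MM}. Hence we get the following strengthening of \cite[Corollary 1.2]{DRE}, which excluded finite complexes in the case of $T^*S^{10}$.

\begin{cor}
For $n\geq6$ and $m\geq1$, the identity component of $\Symp(A^n_m)$ has nonzero rational homology in infinitely many degrees. It is not weakly equivalent to any finite-dimensional CW complex.
\end{cor}

\begin{rmk}
One would like Theorem \ref{thm:twist} to cover the Kervaire sphere whenever that sphere is exotic. We do not prove this; see Section \ref{sec:open}.
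\end{rmk}

\subsection{Relation to earlier work}

The first restriction on the smooth structure of a Lagrangian sphere in $T^*S^N$ is due to Abouzaid \cite{AbFramed}, and his method was extended in \cite{ES,EKS}. Further restrictions were found by Porcelli and Smith \cite{PS} and by Abouzaid, \'Alvarez-Gavela, Courte and Kragh \cite{AACK,AG}. All of these concern the normal invariant, which for spheres is the class in $\Theta_N/bP_{N+1}$. The remaining surgery obstruction is explicitly left open in \cite{AACK,AG}, and Theorem \ref{thm:nearby} shows that it vanishes for spheres of dimension $4j-1$. A recent preprint \cite{OAI} gives a counterexample to the nearby Lagrangian conjecture over a product of spheres, but that Lagrangian is diffeomorphic to the base.

The passage from Dehn twists to Lagrangian spheres is that of \cite{DRE}. The generating functions are supplied by Abouzaid, Courte, Guillermou and Kragh \cite{ACGK}, and their use to frame $L$ follows \cite{AG}. The duality argument in Lemma \ref{lma:sign} is a version of the duality exact sequence of Ekholm, Etnyre and Sabloff \cite{EES}, which is developed for generating functions in \cite{BST}. Difference functions were applied to nearby Lagrangians in \cite{CP}. The use of $K_*(\ZZ)$ in Lemma \ref{lma:framed} is in the spirit of B\"okstedt and Waldhausen \cite{BW}. The classes in Theorem \ref{thm:infinite} are the Pontryagin--Weiss classes \cite{Weiss,KK}.

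The new idea is to make a multiple of $L$ bound a Legendrian with a generating function. This Legendrian has Reeb chords, but its boundary has none, and that forces its signature to vanish.

\section{Preliminaries}

Homology has rational coefficients unless stated otherwise, and $I=[0,1]$.

\subsection{The signature defect}

Let $M$ be a closed oriented $(4j-1)$-manifold and $\theta$ a stable trivialisation of $TM\otimes\CC$. Choose a compact oriented manifold $Z$ with $\partial Z=M$; one exists for all the manifolds we consider. The trivialisation defines relative Pontryagin classes $(-1)^ic_{2i}(TZ\otimes\CC,\theta)\in H^{4i}(Z,M)$. Let $\mathsf L_j(Z,\theta)$ be the Hirzebruch polynomial in these classes. The classical \emph{signature defect} is
\[\delta(M,\theta)=\langle\mathsf L_j(Z,\theta),[Z,M]\rangle-\sign(Z)\in\QQ.\]
It is independent of $Z$, by the signature theorem and Novikov additivity. It is additive under disjoint union and changes sign with the orientation. We use the same notation when $\theta$ is a real stable framing.

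Let $\theta_0$ denote the stable framing of $S^{4j-1}$ which extends over the disc. Then $\delta(S^{4j-1},\theta_0)=0$.

\subsection{Tubes and generating functions}\label{sec:tubes}

We follow the conventions of \cite[Sections 2 and 3]{AG}. Attach a standard unknotted $i$-handle to the half-space $\{u_d\leq0\}\subset\RR^d$. A \emph{tube} of index $i$ is the image of the result under a compactly supported isotopy of $\RR^d$.

A \emph{tube function} on a tube $T$ is a smooth function $T\to(-\infty,0]$ which has $\partial T$ as its regular zero level and equals $u_d$ outside a compact set. The tube functions on $T$ form a convex set. This set contains a Morse function with exactly one critical point, of index $i$.

A \emph{tube bundle} over a compact manifold $B$ is a smooth family of tubes $\mathbf T\subset B\times\RR^d$. A \emph{generating function} is a smooth family $f\colon\mathbf T\to\RR$ of tube functions whose fibrewise gradient $\nabla f\colon\mathbf T\to\RR^d$ is transverse to $0$. The set $W=(\nabla f)^{-1}(0)$ is then a compact manifold with a projection $\pi\colon W\to B$. It has a Lagrangian immersion and a Legendrian immersion
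\[W\to T^*B,\ \ (b,u)\mapsto(b,\partial_bf),\qquad W\to T^*B\times\RR,\ \ (b,u)\mapsto(b,\partial_bf,f).\]
We say that $f$ \emph{generates} $L\subset T^*B$ if the first map is a diffeomorphism onto $L$.

There are two natural stable isomorphisms $TW\otimes\CC\cong\pi^*TB\otimes\CC$.
\begin{itemize}
\item The \emph{Lagrangian isomorphism} identifies both sides with $T(T^*B)|_W$. It depends only on the Lagrangian immersion.
\item The \emph{normal isomorphism} is the complexification of $TW\oplus\RR^d\cong\pi^*TB\oplus\RR^d$, which comes from trivialising the normal bundle of $W\subset B\times\RR^d$ by $\nabla f$.
\end{itemize}
We will not need to compare them. If $B$ is oriented, we orient $W$ using the real isomorphism in the second item. Then $\pi$ has degree $(-1)^i$, which is the signed count of critical points on a fibre.

There are two ways to stabilise a tube, corresponding to adding $y^2$ or $-y^2$ to a function. The second raises the index by one. A generating function for $L$ stabilises to a generating function for $L$ in either case \cite{ACGK}. The direct limit of the spaces of tubes is Waldhausen's space $\cT_\infty$ \cite{Wald}.

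\begin{thm}\label{thm:tubes}
\leavevmode
\begin{enumerate}
\item[(a)] \textup{(\cite{ACGK}; see \cite[Section 2.3]{AG}.)} If $\Sigma$ is a homotopy sphere, every Lagrangian homotopy sphere in $T^*\Sigma$ is generated by a function on some tube bundle over $\Sigma$.
\item[(b)] \textup{(B\"okstedt \cite{Bok}; see \cite[Theorem 4.5]{ACGK}.)} There is a rational homotopy equivalence $BO\to\cT_\infty$. In particular, $\pi_{4j-1}(\cT_\infty)$ is a torsion group.
\end{enumerate}
\end{thm}

\subsection{From Dehn twists to Lagrangian spheres}

For Theorem \ref{thm:infinite} we need the construction behind \eqref{eq:DRE} as well as its conclusion. As explained in \cite[Section 3.3]{DRE}, to prove that $\cD(\alpha)\neq0$ it suffices to treat the case $m\geq2$, $\ell(S^n)=L_2$.

\begin{prp}[{\cite[Section 3.3]{DRE}}]\label{prp:DRE}
Let $m,n\geq2$ and $\ell(S^n)=L_2$. Let $\alpha$ be represented by a family $\phi_s$, $s\in I^k$, which is supported in the interior of a disc and is the identity for $s$ near $\partial I^k$. Suppose that $\cD(\alpha)=0$, and put $P=L_1\times I^{k+1}$. Then there exist:
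\begin{itemize}
\item a neighbourhood $V\subset A^n_m$ of $\bigcup_iL_i$ which deformation retracts onto it;
\item a symplectic embedding $e\colon V\times D^*I^{k+1}\to T^*S^N$ of its product with a small disc cotangent bundle, sending $P$ into the zero-section;
\item a Lagrangian embedding $\iota\colon P\to V\times D^*I^{k+1}$ of the form $\iota(x,q)=(\iota_q(x),q,H(x,q))$, where each $\iota_q\colon L_1\to V$ is Lagrangian.
\end{itemize}
These have the following properties. Near $\partial P$ we have $H=0$. For $q=(s,t)$ with $t$ near $1$, the map $\iota_q$ is $\phi_s$ acting in a fixed disc $D^n\subset L_1$. Near the other faces of $I^{k+1}$ it is the inclusion. Finally,
\[L=(S^N\setminus e(P))\cup e(\iota(P))\]
is an embedded Lagrangian in $T^*S^N$.
\end{prp}

We recall how this arises. By \cite[Lemma 3.3]{DRE} and its proof, the family $\tau_\ell^{-1}\tau_{\ell\circ\phi_s}$ can be deformed, within a Weinstein neighbourhood of $L_2$, to a family which preserves $L_1$ and acts on a disc in $L_1$ by $\phi_s$. The map $\iota$ is the Lagrangian suspension of $L_1$ along a nullhomotopy of this family, shrunk by a Liouville flow. Near the top face, the Hamiltonians which make up $H$ are constant on $L_1$ and vanish outside the Weinstein neighbourhood, so they vanish on $L_1$. The embedding $e$ is that of \cite[Proposition 2.2]{DRE}.

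\section{Invariance of the signature defect}

In this section $N=4j-1\geq7$, $\Sigma$ is an oriented homotopy $N$-sphere, and $L\subset T^*\Sigma$ is a closed exact Lagrangian. Our aim is the following.

\begin{prp}\label{prp:defect}
There is a generating function $f_0$ for $L$, on a tube bundle of even index, with the following property. Let $\theta$ be a stable trivialisation of $T\Sigma\otimes\CC$. Let $\theta_L$ be the stable trivialisation of $TL\otimes\CC$ induced from it by either the Lagrangian isomorphism or the normal isomorphism of $f_0$. Then
\[\delta(L,\theta_L)=\delta(\Sigma,\theta).\]
\end{prp}

\subsection{A Legendrian nullcobordism}

\begin{lma}\label{lma:cob}
There exist $r\geq1$, a compact simply-connected oriented $4j$-manifold $B$, and a generating function $f$ on a tube bundle of even index over $B$, such that:
\begin{enumerate}
\item $\partial B$ consists of $r$ copies of $\Sigma$, and $H_{2j}(B)=0$;
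\item over a collar of each boundary component, the tube bundle and $f$ are pulled back from one fixed generating function $f_0$ for $L$;
\item the Legendrian immersion $W\to T^*B\times\RR$ is injective.
\end{enumerate}
\end{lma}

\begin{proof}
Take a generating function $f_0$ for $L$, and let $t\in\pi_N(\cT_\infty)$ be the class of its tube bundle. By Theorem \ref{thm:tubes}(b) and the finiteness of $\Theta_N$, there is an $r\geq1$ with $rt=0$ and $r[\Sigma]=0$.

Take $r$ copies of $\Sigma\times I$ and join the ends $\Sigma\times\{1\}$ by $r-1$ one-handles, attached at the base points. The new boundary component is $\#^r\Sigma\cong S^N$, and we cap it off with a disc. The resulting manifold $B$ is simply-connected and satisfies (1).

Extend the classifying map $\partial B\to\cT_\infty$ constantly along the cylinders and one-handles. The obstruction to extending it over the disc is $\pm rt=0$. By compactness, after finitely many stabilisations of $f_0$, its tube bundle extends over $B$ as a product near $\partial B$. Stabilising once more if necessary, we make the index even.

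Since tube functions form a convex set, a partition of unity extends $f_0$ to a family of tube functions $f$ satisfying (2). Over the collar, $\nabla f$ is transverse to zero and (3) holds, because $L$ is embedded. We perturb $f$ generically on a compact set away from a smaller collar. Then $\nabla f$ is transverse to zero everywhere.

A failure of (3) is a pair of distinct points in one fibre, both fibrewise critical, at which $\partial_bf$ and $f$ agree. This imposes $2d+4j+1$ conditions on a manifold of dimension $4j+2d$. By multijet transversality it does not occur for generic $f$.
\end{proof}

Thus $W$ is a compact oriented $4j$-manifold whose boundary consists of $r$ copies of $L$, and $\pi\colon W\to B$ has degree one. The Lagrangian immersion $W\to T^*B$ may have double points, but it has none over the collar of $\partial B$.

\subsection{The difference function}

\begin{lma}\label{lma:sign}
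The signature of $W$ is zero.
\end{lma}

\begin{proof}
Write $\mu=2j$. Since $\partial W$ is a union of homotopy spheres, the intersection form on $H_\mu(W)$ is nondegenerate. We will find a subspace equal to its own orthogonal complement.

\smallskip
\emph{Step 1: a compact model.} Include $\RR^{d-1}\times\RR$ in $S^{d-1}\times\RR$, add the ray $\{\infty\}\times(-\infty,0]$ to each tube, and extend $f$ by $u_d$. Delete the zero level of $f$. Then compose $f$ with a diffeomorphism $(-\infty,0)\to\RR$ which is the identity near all the fibrewise critical values. This gives a bundle $E\to B$ of oriented $d$-manifolds without boundary and a \emph{proper} function $f\colon E\to\RR$, unchanged near its fibrewise critical set $W$. Choose $a$ with $|f|\leq a$ on $W$.

On the oriented $(2\mu+2d)$-manifold $X=E\times_BE$, define
\[w(u,v)=f(u)-f(v),\qquad h(u,v)=f(u)+f(v),\qquad\sigma(u,v)=(v,u).\]
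Then $w\circ\sigma=-w$ and $h\circ\sigma=h$. Fix $c>2a$ and $R>c+2a$. For $-c\leq s\leq t\leq c$, put
\[Y[s,t]=\{s\leq w\leq t,\ |h|\leq R\},\qquad Y[s]=Y[s,s].\]
These sets are compact, since $f$ is proper.

On the \emph{side} $S=\{|h|=R\}\cap Y[-c,c]$, both $|f(u)|$ and $|f(v)|$ exceed $a$, so $(w,h)$ is a fibrewise submersion there. Also, $\pm c$ are fibrewise regular values of $w$. Hence $Y[-c,c]\to B$ is a bundle of compact manifolds with corners. Moreover $w$ has a gradient-like vector field tangent to $S$. As $w$ is independent of the collar coordinate, we may take this field tangent also to the part $Y^\partial$ of $Y[-c,c]$ lying over $\partial B$. Thus Morse theory applies to $w$ as it does on a manifold without these two faces.

\smallskip
\emph{Step 2: critical points.} A point $(u,v)$ is critical for $w$ exactly when $u,v\in W$ have the same image in $T^*B$. So the critical set consists of the diagonal copy of $W$ and a set $\mathcal R$ of pairs with $u\neq v$.

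Near the diagonal, write $u=(b,x+y)$ and $v=(b,x-y)$, and put $g=\nabla f(b,x)$. Then
\[w=2\langle y,g\rangle+O(|y|^3).\]
The functions $(y,g)$ trivialise the normal bundle of $W$ in $X$, and $\sigma$ acts by $(y,g)\mapsto(-y,g)$. So $W$ is a Morse--Bott critical manifold of index $d$ at level zero. Its negative bundle $\nu_-=\{g=-y\}$ is trivial, and $\sigma$ exchanges $\nu_-$ with the positive bundle $\nu_+=\{g=y\}$.

In particular $W$ is open in the critical set, so $\mathcal R$ is compact. By Lemma \ref{lma:cob}(3), $w$ does not vanish on $\mathcal R$. Choose $0<\epsilon<c$ with $|w|>\epsilon$ on $\mathcal R$. Since $L$ is embedded, $\mathcal R$ is disjoint from $Y^\partial$.

\smallskip
\emph{Step 3: homology.} For $s<t$ in $\{-c,-\epsilon,\epsilon,c\}$, put
\[H_p(s,t)=H_{p+d}(Y[s,t],Y[s]),\]
and define $H^\partial_p(s,t)$ in the same way over $\partial B$. By Step 2 and the Thom isomorphism,
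\begin{equation}\label{eq:windows}
\begin{gathered}
H_p(-\epsilon,\epsilon)\cong H_p(W),\qquad H_p^\partial(-\epsilon,\epsilon)\cong H_p(\partial W),\\
H^\partial_*(\epsilon,c)=0=H^\partial_*(-c,-\epsilon).
\end{gathered}
\end{equation}
We claim also that
\begin{equation}\label{eq:total}
H_\mu(-c,c)\cong H_\mu(B)=0.
\end{equation}
To see this, deform the tube function on one fibre linearly to a Morse function with a single critical point. We may choose the auxiliary data in Step 1 to suit this path as well, so the fibre of the pair $(Y[-c,c],Y[-c])$ does not change along it. At the end of the path, $w$ has a single critical point on the fibre, of index $i+(d-i)=d$. The fibre pair therefore has homology $\QQ$, concentrated in degree $d$. As $B$ is simply-connected, the Serre spectral sequence gives \eqref{eq:total}.

\smallskip
\emph{Step 4: duality.} The involution $\sigma$ maps $(Y[-t,-s],Y[-t])$ to $(Y[s,t],Y[t])$. So the intersection number in $Y[s,t]$ defines a pairing
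\[H_p(s,t)\otimes H_{2\mu-p}(-t,-s)\to\QQ,\qquad\langle\xi,\eta\rangle=\xi\cdot\sigma_*\eta.\]
By Poincar\'e--Lefschetz duality, it becomes perfect if the first factor is taken relative to $S$ and $Y^\partial$ as well as $Y[s]$. Adding $S$ has no effect, because $w$ makes $S$ a product. Adding $Y^\partial$ has no effect provided $H_p^\partial(s,t)=H^\partial_{p-1}(s,t)=0$. Since $H_\mu(\partial W)=H_{\mu-1}(\partial W)=0$, it follows from \eqref{eq:windows} that both pairings
\[H_\mu(-\epsilon,\epsilon)\otimes H_\mu(-\epsilon,\epsilon)\to\QQ,\qquad H_{\mu+1}(\epsilon,c)\otimes H_{\mu-1}(-c,-\epsilon)\to\QQ\]
are perfect.

Up to one overall sign, the first pairing is the intersection form of $W$. Indeed, a cycle $z$ in $W$ corresponds to the descending disc bundle over $z$, which is tangent to $\nu_-$. The image under $\sigma$ of the disc bundle over another cycle $z'$ is tangent to $\nu_+$. Away from $W$, we have $w<0$ on the first and $w>0$ on the second, so they meet exactly in $z\cap z'$. The sign relating the two intersection numbers is the same at every point, because $W$ was oriented using $g$.

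Now consider the connecting homomorphisms
\[H_{\mu+1}(\epsilon,c)\xrightarrow{\ \partial_+\ }H_\mu(-\epsilon,\epsilon)\xrightarrow{\ \partial_-\ }H_{\mu-1}(-c,-\epsilon).\]
They satisfy $\langle\partial_+\xi,\eta\rangle=\pm\langle\xi,\partial_-\eta\rangle$. Indeed, up to sign, both sides are the intersection number of the cycles $\partial\xi$ and $\sigma(\partial\eta)$ in the level $Y[\epsilon]$. As the pairings are perfect,
\[(\OP{im}\partial_+)^\perp=\ker\partial_-.\]

On the other hand, the exact sequence of a triple shows that $\ker\partial_-$ is the image of the map $H_\mu(-c,\epsilon)\to H_\mu(-\epsilon,\epsilon)$. The connecting map $H_{\mu+1}(\epsilon,c)\to H_\mu(-c,\epsilon)$ is surjective by \eqref{eq:total}. The composite of these two maps is $\partial_+$, so $\ker\partial_-=\OP{im}\partial_+$. Hence $\OP{im}\partial_+$ is its own orthogonal complement, and $\sign(W)=0$.
\end{proof}

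\subsection{Proof of Proposition \ref{prp:defect}}

Take $f_0$, $B$ and $W$ as in Lemma \ref{lma:cob}. Each of the two stable isomorphisms $TW\otimes\CC\cong\pi^*TB\otimes\CC$ restricts, over every boundary component, to the corresponding isomorphism for $L$. Hence $\mathsf L_j(W,\theta_L)=\pi^*\mathsf L_j(B,\theta)$. The map $\pi$ has degree one, and $\sign(W)=0=\sign(B)$. Therefore
\[r\,\delta(L,\theta_L)=\langle\mathsf L_j(W,\theta_L),[W,\partial W]\rangle=\langle\mathsf L_j(B,\theta),[B,\partial B]\rangle=r\,\delta(\Sigma,\theta).\]
Dividing by $r$ proves the proposition.\qed

\section{Proofs of Theorems \ref{thm:twist} and \ref{thm:nearby}}

\subsection{The framed bordism class}

The signature defect alone does not determine a homotopy sphere, because it depends on the framing. To control the framing we use two results about the unit map $\Omega^\infty S^\infty\to K(\ZZ)$ to the algebraic $K$-theory space of the integers.

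\begin{thm}\label{thm:K}
\leavevmode
\begin{enumerate}
\item[(a)] \textup{(Dwyer--Weiss--Williams \cite{DWW}.)} Let $F\to\Sigma$ be a smooth bundle of compact manifolds, possibly with boundary, whose fibres have free integral homology. Let $\chi(F)\in\pi^0_s(\Sigma)$ be the stable cohomotopy class given by the Becker--Gottlieb transfer. Its image in $[\Sigma,K(\ZZ)]$ is the alternating sum of the classes of the local systems $H_p(F_b;\ZZ)$.
\item[(b)] \textup{(Quillen \cite{Quillen}.)} The map $\pi^s_{4j-1}\to K_{4j-1}(\ZZ)$ is injective on the image of the $J$-homomorphism.
\end{enumerate}
\end{thm}

Let $L$ and $\Sigma$ be as in Theorem \ref{thm:nearby}, and let $f_0$ be as in Proposition \ref{prp:defect}. Choose a real stable framing $\theta$ of $\Sigma$. Let $\theta_L$ be the real stable framing of $L$ obtained from $\theta$ and $\nabla f_0$.

\begin{lma}\label{lma:framed}
If $[L]-[\Sigma]\in bP_{N+1}$, then $(L,\theta_L)$ is framed bordant to $(\Sigma,\theta)$.
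\end{lma}

\begin{proof}
The framed submanifold $L=(\nabla f_0)^{-1}(0)\subset\Sigma\times\RR^d$ has a Pontryagin--Thom class
\[1+x\in\pi^0_s(\Sigma)=\ZZ\oplus\pi^s_N,\]
and $[L,\theta_L]-[\Sigma,\theta]=x$ in $\pi^s_N$. This difference is represented by a framing of $L\#(-\Sigma)$, which bounds a parallelisable manifold. So $x$ lies in the image of $J$ \cite[Section 4]{KM}.

Intersect the tubes with a large ball in $\RR^d$ and round the corners. This gives a smooth bundle $F\to\Sigma$ whose fibres are compact codimension zero submanifolds of $\RR^d$, homotopy equivalent to $S^i$. For such a bundle, $\chi(F)$ is the Pontryagin--Thom class of the zero set of any fibrewise vector field which points outwards along the boundary.

The field $\nabla f_0$ points outwards along the boundaries of the tubes. Near the sphere bounding the large ball, both the tubes and $f_0$ are independent of the point of $\Sigma$. We can therefore make $\nabla f_0$ point outwards along all of $\partial F$ by a modification which is also independent of the point of $\Sigma$. The new zeros form a constant family. Hence $\chi(F)$ and $1+x$ differ by an integer.

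Since $\Sigma$ is simply-connected, the local systems $H_p(F_b;\ZZ)$ are trivial. By Theorem \ref{thm:K}(a), $x$ maps to zero in $K_N(\ZZ)$. By Theorem \ref{thm:K}(b), $x=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:nearby}}

By Lemma \ref{lma:framed} there is a stably framed manifold $Z$ with framed boundary $(L,\theta_L)\sqcup-(\Sigma,\theta)$. Its relative Pontryagin classes vanish, so Proposition \ref{prp:defect} gives
\[-\sign(Z)=\delta(L,\theta_L)-\delta(\Sigma,\theta)=0.\]
Join the two boundary components by a one-handle. We find that $L\#(-\Sigma)$ bounds a stably parallelisable manifold of signature zero. By \cite[Theorem 7.5]{KM} it is zero in $\Theta_N$.\qed

\subsection{Proof of Theorem \ref{thm:twist}}

Suppose that $\cD(\alpha)=0$. By \cite[Theorem 1 and Proposition 1.1]{DRE}, the sphere $S_\alpha$ has a Lagrangian embedding in $T^*S^N$ and lies in $bP_{N+1}$. If $N$ is even then $S_\alpha$ is standard. If $N\equiv1\bmod4$ it is standard or the Kervaire sphere. If $N\equiv3\bmod4$ it is standard by Theorem \ref{thm:nearby}. Each case contradicts the hypothesis.\qed

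\begin{proof}[Proof of Corollary \ref{cor:pi0}]
The isotopy class of a twist is unchanged by an isotopy of the parametrisation and by the action of $O(n+1)$. This gives one direction.

For the other, compose $\phi$ with a reflection if necessary, so that $\psi^{-1}\phi$ preserves orientation. Apply Theorem \ref{thm:twist} to the parametrisation $\ell\circ\psi$ and the class $\alpha=[\psi^{-1}\phi]$. If the twists are isotopic then $S_\alpha$ is standard. For $n\geq5$ the map $\pi_0(\Diff^+(S^n))\to\Theta_{n+1}$ is injective \cite{Cerf}, so $\psi^{-1}\phi$ is isotopic to the identity.
\end{proof}

\section{Proof of Theorem \ref{thm:infinite}}

Write $N=n+k+1=4j-1$. Since $k\geq n$ we have $N>2n$, so $\pi_N(U(n))$ is finite. We first find families whose homotopy sphere has a preferred framing with nonzero defect. We then show that a nullhomotopy of the Dehn twists would force that defect to vanish.

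\subsection{Vertical framings}

Let $\phi_s$, $s\in I^k$, be a family of diffeomorphisms of $D^n$ which is the identity near $\partial D^n$ and for $s$ near $\partial I^k$. Extending by the identity, we regard it as a family in $\Diff^+(S^n)$.

Put $Q=D^n\times I^{k+1}$. Define $\Phi\colon\partial Q\to\partial Q$ by $\Phi(x,s,1)=(\phi_s(x),s,1)$, and by the identity on the other faces. Embed $Q$ in $S^N$ and form the homotopy sphere
\[S_\phi=(S^N\setminus\OP{int}Q)\cup_\Phi Q,\]
where a point $z\in\partial Q$ of the second piece is glued to $\Phi(z)$.

A \emph{vertical framing} of $\phi$ is a map $v\colon Q\to GL_n(\RR)$ extending the derivative in the $D^n$-direction, $\partial_x\Phi\colon\partial Q\to GL_n(\RR)$. It determines a stable framing $\theta_v$ of $S_\phi$ as follows. Arrange that $\theta_0$ is the coordinate framing on $Q\subset S^N$. Use $\theta_0$ on the first piece of $S_\phi$, and $v\oplus1$ on the second. The full derivative of the gluing map is block triangular, with diagonal blocks $\partial_x\Phi$ and $1$. The two framings therefore match once its off-diagonal block is scaled to zero.

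\begin{lma}\label{lma:weiss}
There is a class $\alpha\in\pi_k(\Diff_\partial(D^n))$ such that every nonzero multiple of $\alpha$ has a representative $\phi$ and a vertical framing $v$ with $\delta(S_\phi,\theta_v)\neq0$.
\end{lma}

\begin{proof}
Let $\Top(n)$ be the group of homeomorphisms of $\RR^n$ fixing the origin. Smoothing theory \cite{BL,KS} gives Morlet's isomorphism
\[\pi_k(\Diff_\partial(D^n))\cong\pi_N(\Top(n),GL_n(\RR)),\]
which has the following description. By the Alexander trick, $\Phi$ extends to a homeomorphism $\overline\Phi$ of $Q$ over $I^{k+1}$. The map induced by $\overline\Phi$ on vertical tangent microbundles gives $\partial_x\overline\Phi\colon Q\to\Top(n)$, extending $\partial_x\Phi$. This is the relative class corresponding to $\phi$.

Let $\gamma\in\pi_N(\Top(n))$, and let $\alpha(\gamma)$ correspond to its image in the relative group. Represent $\alpha(\gamma)$ by $\phi$. By the exact sequence of the pair, $\phi$ has a vertical framing $v$ such that $\partial_x\overline\Phi\cup v\colon S^N\to\Top(n)$ represents $\gamma$.

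Now $\overline\Phi$, together with the identity on the first piece, defines a homeomorphism $S_\phi\to S^N$. Under it, $\theta_v$ and $\theta_0$ differ, as stable topological framings, by the stabilisation of $\pm\gamma$. Use this homeomorphism to glue a disc $D^{4j}$ to a smooth oriented nullbordism of $S_\phi$. The signature theorem for the resulting closed topological manifold gives
\[\delta(S_\phi,\theta_v)=\pm\langle\mathsf L_j(\xi_\gamma),[S^{4j}]\rangle,\]
where $\xi_\gamma$ is the $\RR^n$-bundle over $S^{4j}$ with clutching function $\gamma$. The right-hand side is a fixed nonzero multiple of the Pontryagin number $\langle p_j(\xi_\gamma),[S^{4j}]\rangle$.

Krannich and Kupers \cite[Theorem A]{KK} proved that for all $n\geq6$ and $j\geq1$ there is an $\RR^n$-bundle over $S^{4j}$ whose rational class $p_j$ is nonzero. Take $\gamma$ to be its clutching function, and $\alpha=\alpha(\gamma)$. Both $\alpha(\gamma)$ and the Pontryagin number are additive in $\gamma$, so the lemma follows.
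\end{proof}

\subsection{Comparing the framings}

\begin{lma}\label{lma:compare}
If $\phi$ has a vertical framing $v$ and $\cD([\phi])=0$, then $\delta(S_\phi,\theta_v)=0$.
\end{lma}

\begin{proof}
Let $L\subset T^*S^N$ be given by Proposition \ref{prp:DRE}. Taking $Q=D^n\times I^{k+1}\subset P$ identifies $L$ with $S_\phi$, up to orientation. The framing $\theta_0$ stably trivialises the complex vector bundle $T(T^*S^N)$, and hence $TL\otimes\CC$. Call this last trivialisation $\theta_L$. By Proposition \ref{prp:defect}, applied to the Lagrangian isomorphism,
\[\delta(L,\theta_L)=\delta(S^N,\theta_0)=0.\]
It remains to show that $\theta_L$ is homotopic to $\theta_v\otimes\CC$.

On the image of $e$ we have $T(T^*S^N)=TV\oplus\CC^{k+1}$. The space $V$ is homotopy equivalent to an $n$-dimensional complex, and $U/U(n)$ is $2n$-connected. After a homotopy of the complex trivialisation $\theta_0$, we may therefore assume that on the image of $e$ it is the stabilisation of a trivialisation $\vartheta\colon TV\to\CC^n$. We may also assume that $\vartheta$ is the coordinate trivialisation over $D^n\subset L_1$. Since $Q$ is contractible and $U$ is a connected group, these homotopies do not affect the homotopy class of $\theta_v\otimes\CC$.

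For $(a,b)\in TL_1\oplus\RR^{k+1}$ and $\lambda\in[0,1]$, put
\[G_\lambda(a,b)=\big(d\iota_q(a)+\lambda\,\partial_q\iota_q(b),\ \ b,\ \ \lambda\,\partial_xH(a)+\lambda^2\,\partial_qH(b)\big).\]
Then $G_1=d\iota$ and $G_0=d\iota_q\oplus1$. For $\lambda>0$, the map $G_\lambda$ is obtained from $d\iota$ by precomposing with $(a,b)\mapsto(a,\lambda b)$ and postcomposing with the linear symplectic map $(y,q,p)\mapsto(y,q/\lambda,\lambda p)$. So every $G_\lambda$ is injective with Lagrangian image, and complexifies to an isomorphism. Along $\partial P$ we have $H=0$, and this homotopy is exactly the scaling of the off-diagonal block used to define $\theta_v$.

Thus $\theta_L$ is homotopic to the trivialisation given by $\theta_0$ outside $P$ and by $(\vartheta\circ d\iota_q)\oplus1$ on $P$. The trivialisation $\theta_v\otimes\CC$ is given by $\theta_0$ outside $P$, by $\vartheta\oplus1$ on $P\setminus Q$, and by $v\oplus1$ on $Q$. On $P$, both are stabilisations of trivialisations of the rank $n$ bundle $TL_1\otimes\CC$, and these agree over $\partial P$.

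The two therefore differ by a map $L\to GL_n(\CC)$, equal to the identity outside $P$. Its class lies in the finite group $\pi_N(U(n))$, and so maps to zero in $\pi_N(U)\cong\ZZ$. Hence the two stable trivialisations are homotopic.
\end{proof}

\subsection{Proof of Theorem \ref{thm:infinite}}

Let $\alpha$ be the class from Lemma \ref{lma:weiss}, regarded as an element of $\pi_k(\Diff^+(S^n))$. For each $r\geq1$, the class $r\alpha$ has a representative with a vertical framing of nonzero defect. By Lemma \ref{lma:compare}, $r\,\cD(\alpha)=\cD(r\alpha)\neq0$.\qed

\section{Open questions}\label{sec:open}

\begin{quest}
Can an exotic Kervaire sphere have a Lagrangian embedding in $T^*S^{4j+1}$? A negative answer would remove the last exception from Theorem \ref{thm:twist} and extend Corollary \ref{cor:pi0} to all $n\geq5$. The group $\pi_{4j+1}(\cT_\infty)$ is also torsion, so Lemma \ref{lma:cob} has an analogue. However, passing to $r$ copies of $L$ is harmless for the rational invariant $\delta$ and can destroy an invariant of order two. An Arf invariant version of Lemma \ref{lma:sign} would not be enough without $2$-primary information about the tube bundle.
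\end{quest}

\begin{quest}
Is $\cD$ injective on $\pi_k(\Diff_\partial(D^n))$ for $k\geq1$? Our arguments only detect a class through its homotopy sphere or its signature defect. They do not decide, for instance, whether the rational classes coming from the algebraic $K$-theory of $\ZZ$, for $n$ odd and $k$ small compared with $n$, survive in $\pi_k(\Symp(T^*S^n))$.
\end{quest}

\end{document}
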